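\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\half}{\tfrac12}

\title{On the Theta-Weighted Trace Formula for $\mathfrak{u}(n)$\\ and CM Elliptic Curves over $S_n$-Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

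\begin{abstract}
Let $A/\Q$ be an elliptic curve with complex multiplication such that $L(A,1)\neq0$. It is shown that for every $n\geq2$ there are infinitely many $S_n$-fields $E$ of each signature with $L(A/E,1)\neq0$, and infinitely many totally real ones over which $A$ acquires no new points. The proof integrates the kernel function of the Lie algebra $\mathfrak{u}(n)$ against a theta function, which is the unitary counterpart of a mirabolic Eisenstein series.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be an elliptic curve over $\Q$ and let $E$ be an $S_n$-field, that is, a number field of degree $n$ whose normal closure has Galois group $S_n$. There is a factorization
\begin{equation}
L(A/E,s)=L(A,s)\,L(A,\rho_E,s)
\end{equation}
where $\rho_E$ is the standard Artin representation of dimension $n-1$, and the second factor conjecturally measures the growth of the rank from $\Q$ to $E$. Extending Goldfeld's conjecture, Lemke Oliver--Thorne \cite{LT21} predict that the rank stays the same for half of all $S_n$-fields. Their theorems concern the other half: by writing down points, they find for every $n$ many fields over which the rank grows. When $L(A,1)\neq0$, the first question about the stable half is whether infinitely many $S_n$-fields satisfy
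\begin{equation}\label{question}
L(A/E,1)\neq0\qquad\textrm{and}\qquad A(E)=A(\Q).
\end{equation}

For $n=2$ this follows from the non-vanishing theorems of Waldspurger \cite{W91} and Friedberg--Hoffstein \cite{FH95} together with Kolyvagin's work. Analogous questions for abelian extensions are studied by Fearnley--Kisilevsky--Kuwata \cite{FKK12}, Mazur--Rubin \cite{MR18} and Fischer--Nordentoft \cite{FN26}. Keliher \cite{Ke24} obtains rank stability in quartic fields by $2$-descent, and Shankar--S\"odergren--Templier \cite{SST21} prove the non-vanishing of the simpler value $\zeta_E(\half)$ for infinitely many $S_3$-fields. These arguments depend on characters, on solvability, or on a parametrization of rings of small rank, none of which is available for large $n$.

There is, however, a construction which treats all extensions of degree $n$ alike. Building on Zagier \cite{Z81}, Jacquet--Zagier \cite{JZ87} and Chaudouard \cite{C02}, Cheng \cite{Ch20} considers the integral
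\begin{equation}\label{mirabolic}
\int\Big(\sum_{X\in\mathfrak{gl}_n(F)}f(g^{-1}Xg)\Big)\mathrm{Eis}(g,s)\dd g
\end{equation}
over the adelic quotient of $\mathrm{PGL}(n)$, where $\mathrm{Eis}(g,s)$ is a mirabolic Eisenstein series. An elliptic class contributes a multiple of the zeta function of $F[X]$, whatever its Galois group, while the kernel is unchanged by the Fourier transform $f\leftrightarrow\widehat f$. Thus Poisson summation produces linear relations among the zeta functions of different algebras.

Suppose that $A$ has complex multiplication by $F'$. Then $L(A/E,1)$ is a Hecke $L$-value of $E\otimes F'$, but applying (\ref{mirabolic}) over $F'$ leads to extensions of $F'$ which need not descend to $\Q$. The remedy is to replace $\mathrm{GL}(n)$ by a unitary group and the Eisenstein series by a theta function. The torus periods of this theta function detect central Hecke $L$-values, by Rogawski \cite{R92}, Yang \cite{Y97} and Borade et al.\ \cite{B24}. For $n=3$, Baki\'c--Horawa--Li-Huerta--Sweeting \cite{BHLS25} use such periods to relate cubic twists of CM forms to Fourier coefficients on $G_2$. This appears to be the closest earlier work.

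The aim here is to answer the question above for CM curves in every degree. If $A$ has complex multiplication and $L(A,1)\neq0$, then there is $c_n>0$ such that, as $x\to\infty$,
\begin{equation}
\#\big\{\textrm{totally real $S_n$-fields $E$ satisfying (\ref{question})},\ \mathrm{disc}(E)\leq x\big\}\gg x^{c_n}.
\tag{Theorem \ref{elliptic theorem}}
\end{equation}
The non-vanishing is also obtained in every other signature, and for all conjugate symplectic Hecke characters of CM fields with non-zero central value. No earlier non-vanishing theorem for $L(A/E,1)$ over $S_n$-fields of large degree is known to the author.

The proof isolates on one side of the trace formula the split algebra $\Q^n$, whose $L$-value is $L(A,1)^n$, and forces the other side to consist of $S_n$-fields. This way of using a simple trace formula on a Lie algebra is due to Waldspurger \cite{W97}. The new ingredient is Proposition \ref{local proposition}, by which the Fourier transform of a split local mirabolic integral meets every type of maximal torus. The regularization of the non-elliptic terms, which \cite{Ch20} notes is incomplete, is not needed.

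\section{Preliminaries and the quadratic example}

\paragraph{Algebraic notation}
Let $F$ be a totally real field and $F'$ a totally imaginary quadratic extension. Fix $\delta\in F'^\times$ with $\bar\delta=-\delta$. For an \'etale $F$-algebra $E$ put $E'=E\otimes_FF'$ and $E_v=E\otimes_FF_v$. At a finite place $v$, let $O_v$, $\varpi$ and $q$ denote the ring of integers, a uniformizer and the size of the residue field.

Let $(V,h)$ be a non-degenerate hermitian space over $F'$ of dimension $n\geq2$, let $G=\mathrm{U}(V)$, and let $\g$ be the $F$-space of self-adjoint endomorphisms of $V$. Multiplication by $\delta$ identifies $\g$ with the Lie algebra of $G$. Write $X\cdot\ad(g)=g^{-1}Xg$, and let $p_X\in F[t]$ be the characteristic polynomial of $X\in\g(F)$.

If $p_X$ is separable and $E=F[X]$, then $V$ is free of rank one over $E'$, and $h=\tr_{E'/F'}\circ h_X$ for a unique $E'/E$-hermitian form $h_X$. The centralizer $G_X$ is the unitary group of this hermitian line. The following standard facts hold for such $X$.
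\begin{itemize}
\item[(a)] Conjugacy classes with polynomial $p_X$ are distinguished by their hermitian lines. Hence there is only one local class at a place split in $F'$, and by the Hasse norm theorem an element of $\g(F)$ which is everywhere locally conjugate to $X$ is conjugate to $X$ under $G(F)$.
\item[(b)] For almost all $v$, the elements of $\g(O_v)$ with polynomial $p_X$ form the single orbit $X\cdot\ad(G(O_v))$, because units are norms from an unramified extension.
\item[(c)] Let $\Omega_v$ be a neighbourhood of $1$ in $G(F_v)$. If $Z\in\g(F_v)$ is close enough to $X$, then $F_v[Z]\simeq E_v$, and if moreover $p_Z=p_X$ then $Z\in X\cdot\ad(\Omega_v)$. This follows from the implicit function theorem.
\end{itemize}

\paragraph{Analytic notation}
Let $\A$ be the adele ring of $F$ and $\psi$ a non-trivial character of $\A/F$. With respect to $\langle X,Y\rangle=\tr(XY)$ and the self-dual measure, put
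\[
\widehat f(X)=\int_{\g(\A)}f(Y)\overline\psi(\langle X,Y\rangle)\dd Y,\qquad
K(g;f)=\sum_{X\in\g(F)}f\big(X\cdot\ad(g)\big)
\]
for $f\in\mathcal S(\g(\A))$. Poisson summation gives $K(g;f)=K(g;\widehat f)$.

Fix a Hecke character $\chi$ of $F'$ which is conjugate symplectic, meaning that its restriction to $\A^\times$ is the quadratic character $\eta$ of $F'/F$. It is unitary. The character $\chi_E=\chi\circ\mathrm N_{E'/F'}$ is conjugate symplectic for $E'/E$, and $L(s,\chi_E)$ denotes the product of the Hecke $L$-functions of its components.

\paragraph{Theta functions}
The form $\tr_{F'/F}(\delta h)$ makes $V$ a symplectic space over $F$. Let $\mathcal S$ be the smooth Schr\"odinger representation of its adelic Heisenberg group with central character $\psi$. Up to scalars, $\mathcal S$ carries a unique non-zero continuous functional $\Theta$ invariant under the rational points of the Heisenberg group. By Gelbart--Rogawski \cite{GR91} and Kudla \cite{Ku94}, the character $\chi$ determines a Weil representation $\omega=\otimes_v\omega_v$ of $G(\A)$ on $\mathcal S$, compatible with the action of $G$ on the Heisenberg group, under which $G(F)$ fixes $\Theta$. The theta function
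\[
\theta(g;\Phi)=\Theta\big(\omega(g)\Phi\big)
\]
has moderate growth on $G(F)\backslash G(\A)$.

If $v=w\bar w$ splits in $F'$, the action on $V_w$ identifies $G(F_v)$ with $\mathrm{GL}_n(F_v)$ and $\g(F_v)$ with $\mathfrak{gl}_n(F_v)$. In the model attached to the polarization $V_w\oplus V_{\bar w}$, which consists of Schwartz functions of a row vector $x\in F_v^n$,
\begin{equation}\label{split model}
\omega_v(g)\Phi(x)=\chi_w(\det g)\,|\det g|^{1/2}\,\Phi(xg).
\end{equation}
Some conventions have $\chi^{-1}$ in place of $\chi$. This is harmless, since $L(s,\chi_E^{-1})=L(s,\chi_E)$.

\paragraph{The periods of Rogawski and Yang}
The same construction applies to a hermitian line $W$ over any quadratic extension $E'/E$ of number fields. Fix the additive character, the element $\delta$ and a conjugate symplectic character $\xi$, and let
\[
\Per_W(\Phi)=\int_{\mathrm U(W)(E)\backslash\mathrm U(W)(\A_E)}\theta(t;\Phi)\dd t.
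\]
The following results are due to Rogawski \cite{R92} and Yang \cite{Y97}; see \cite{B24} for an account over general number fields.
\begin{itemize}
\item[(d)] $L(\half,\xi)\neq0$ if and only if the functional $\Per_W$ is non-zero for some hermitian line $W$.
\item[(e)] At a real place of $E$ which is complex in $E'$, the local Weil representation has a non-zero invariant functional for exactly one of the two local hermitian lines.
\end{itemize}

\paragraph{Local integrals of Tate and Igusa}
Let $v$ be finite. For a quasi-character $\nu$ of $F_v^\times$ and $\Xi\in\mathcal S(F_v)$, Tate's functional equation \cite{T50} is the identity of meromorphic continuations
\begin{equation}\label{tate}
\int_{F_v}\Xi(a)\nu(a)\dd a=\gamma(\nu)\int_{F_v}\widehat\Xi(a)\nu(a)^{-1}\frac{\mathrm da}{|a|}.
\end{equation}
The factor $\gamma(\nu)$ is finite and non-zero unless $\nu=1$ or $\nu=|\cdot|^{-1}$. For unramified data it equals $(1-\nu(\varpi)^{-1})/(1-\nu(\varpi)q^{-1})$.

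Let $D_1,D_2$ be non-zero polynomials on $F_v^m$, let $\Xi\in\mathcal S(F_v^m)$, and let $\lambda$ be a unitary character of $F_v^\times$. Igusa's rationality theorem in several variables \cite{L89} states that for $\mathrm{Re}(s),\mathrm{Re}(s')>1$,
\begin{equation}\label{igusa}
\int_{F_v^m}\Xi\cdot\lambda(D_1)\,|D_1|^{s-1}|D_2|^{s'-1}=\frac{R(s,z)}{Q(s,z)},\qquad z=q^{-s'},
\end{equation}
where $R$ is a Laurent polynomial in $q^{-s}$ and $z$, and $Q$ is a finite product of factors
\begin{equation}\label{factors}
1-q^{a-bs}\lambda(\varpi)^bz^c,\qquad a\in\Z,\quad b,c\in\Z_{\geq0},\quad (b,c)\neq(0,0).
\end{equation}

\paragraph{The theorem of Kolyvagin--Logachev}
The passage from $L$-values to rational points is the theorem of \cite{KL91}, in the generality provided by \cite{N07}, \cite{YZZ13} and \cite{FH95}.
\begin{itemize}
\item[(f)] Let $A$ be a modular elliptic curve over a totally real field $E$, whose automorphic representation is square-integrable at some finite place. If $L(A/E,1)\neq0$, then $A(E)$ and the Tate--Shafarevich group of $A/E$ are finite.
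\end{itemize}

\paragraph{The example of $\mathfrak u(2)$}
This paragraph is only motivation. For $n=2$ the adjoint group of $G$ is an inner form of $\mathrm{PGL}(2)$, and the integral of $K(g;f)\theta(g;\Phi)$ is essentially the Shintani lift of a CM form. Its invariance under $f\leftrightarrow\widehat f$ is the automorphy which underlies \cite{W91}.

At a split place, the local integral attached to $\mathrm{diag}(y_1,y_2)$ reduces to the integral of a Schwartz function of three variables $x_1,x_2,N$ against
\[
\mu(x_1)\,\mu\big(x_1N+(y_2-y_1)x_2\big),\qquad\mu=\chi_w|\cdot|^{-1/2}.
\]
At $y_1=y_2$ this becomes $\mu(x_1)^2\mu(N)$, whose Fourier transform is given by (\ref{tate}). The degenerate integral diverges, so it cannot be treated as an ordinary limit. It will be recovered instead as a residue of (\ref{igusa}), and this works for every $n$.

\section{Contributions from the elliptic locus}

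Fix a finite place $v_0$ of $F$ which is inert in $F'$.

\begin{definition}
An element $X$ of $\g(F_{v_0})$ or of $\g(F)$ is admissible if $F_{v_0}[X]\simeq F_{v_0}^n$. A function $f=\otimes_vf_v\in\mathcal S(\g(\A))$ is admissible if $f_{v_0}$ is supported on admissible elements.
\end{definition}

If $X$ is admissible, then $V_{v_0}$ is an orthogonal sum of $n$ eigenlines with distinct eigenvalues. So $X$ stabilizes no non-zero totally isotropic subspace, and $G_X$ is anisotropic. For an admissible $X\in\g(F)$ with conjugacy class $\oo$, put
\begin{align*}
\Per_X(\Phi)&=\int_{G_X(F)\backslash G_X(\A)}\theta(t;\Phi)\dd t,\\
I_\oo(f;\Phi)&=\int_{G_X(\A)\backslash G(\A)}f\big(X\cdot\ad(g)\big)\Per_X\big(\omega(g)\Phi\big)\dd g.
\end{align*}

\begin{proposition}\label{trace formula}
If $f$ and $\widehat f$ are admissible, then
\[
\sum_\oo I_\oo(f;\Phi)=\int_{G(F)\backslash G(\A)}K(g;f)\theta(g;\Phi)\dd g=\sum_\oo I_\oo(\widehat f;\Phi),
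\]
where $\oo$ ranges over the admissible classes, and all three expressions converge absolutely.
\end{proposition}

\begin{proof}
It is enough to show that $K(g;|f|)\,|\theta(g;\Phi)|$ is integrable for admissible $f$. The identities then follow by unfolding $K(g;f)=K(g;\widehat f)$ class by class.

If $G$ is anisotropic, the quotient is compact. Otherwise write an element of a Siegel set as $g=ag_0$, where $g_0$ lies in a fixed compact set and $a$ is an archimedean point of a maximal split torus on which the simple roots $\alpha$ are real and bounded below by a positive constant. Put $|a|=\max_\alpha\alpha(a)$. The elements $X$ which contribute lie in a fixed lattice of $\g(F\otimes\mathbb R)$, and $\delta X$ lies in no proper rational parabolic subalgebra. Hence for each $\alpha$ it has a non-zero component in a negative root space involving $\alpha$, and therefore $\|X\cdot\ad(a)\|\gg|a|$. Also $\|X\|\ll|a|^C\|X\cdot\ad(a)\|$ for some $C$. Since $f$ is Schwartz, $K(g;|f|)\ll_k|a|^{-k}$ for every $k$, which outweighs the moderate growth of $\theta$.
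\end{proof}

The next statement is essentially contained in \cite{B24}. A proof is included to fix the normalizations.

\begin{proposition}\label{period proposition}
Let $X\in\g(F)$ be admissible. Write $E=F[X]$ as a product of fields $E_i$, and $V=\bigoplus_iW_i$ accordingly. Then $\Per_X$ is a non-zero multiple of $\bigotimes_i\Per_{W_i}$, where $\Per_{W_i}$ is formed with $\psi\circ\tr_{E_i/F}$, $\delta$ and $\chi_{E_i}$. Consequently, if $\Per_X\neq0$ then
\begin{itemize}
\item $L(\half,\chi_E)\neq0$, and
\item for each real place $v$ of $F$, the number of complex factors of $E_v$ is the Witt index of $V_v$.
\end{itemize}
\end{proposition}

\begin{proof}
Each $E_i'$ is a field, because of the place $v_0$. The symplectic form on $V$ is the sum of the traces of those on the $W_i$. So $\mathcal S$ is the completed tensor product of their Schr\"odinger representations, and by uniqueness $\Theta$ is proportional to the product of their theta functionals.

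The group $G_X(\A)$ now acts on $\mathcal S$ in two ways, through $\omega$ and through the Weil representations of the lines $W_i$. By Schur's lemma the two actions differ by a character $\kappa$. It is trivial on $G_X(F)$, since both actions of $G_X(F)$ fix $\Theta$. It is also trivial at each place $v$ split in $F'$, since both actions are given there by (\ref{split model}) and the determinant restricts to $\mathrm N_{E_v/F_v}$. The Hecke character $z\mapsto\kappa(z/\bar z)$ of $E_i'$ is thus trivial at almost all primes of degree one, hence trivial. By Hilbert's Theorem 90, $\kappa=1$. This proves the factorization, and the first consequence follows from (d).

The local data at all real places of $E$ above $v$ are the same, so by (e) the corresponding hermitian lines have the same sign. Each complex factor of $E_v$ contributes a hyperbolic plane to $V_v$. This gives the second consequence.
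\end{proof}

Let $v=w\bar w$ split in $F'$, and let $Y\in\mathfrak{gl}_n(F_v)$ be diagonal with distinct entries. By the uniqueness of Tate's local functionals, the $G_Y(F_v)$-invariant functionals on (\ref{split model}) are the multiples of
\[
\ell_v(\Phi)=\int_{F_v^n}\Phi(x)\,\chi_w(x_1\cdots x_n)\,|x_1\cdots x_n|^{-1/2}\dd x.
\]
Define
\begin{equation}\label{local integral}
I_v(Y;f,\Phi)=\int_{G_Y(F_v)\backslash G(F_v)}f\big(Y\cdot\ad(g)\big)\,\ell_v\big(\omega_v(g)\Phi\big)\dd g.
\end{equation}
Up to a constant this is the local factor of a regular term of (\ref{mirabolic}), twisted by $\chi_w$ and evaluated at $s=\half$.

\begin{proposition}\label{isolation}
Let $Y\in\g(F)$ be admissible with $\Per_Y\neq0$. Let $\Sigma_0\ni v_0$ and $\Sigma_1$ be disjoint finite sets of finite places. Suppose that each $v\in\Sigma_1$ splits in $F'$ and splits completely in $F[Y]$, and that $f_v,\Phi_v$ are given with $I_v(Y;f_v,\Phi_v)\neq0$. Then these extend to pure tensors $f$ and $\Phi$ such that
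\begin{itemize}
\item for $v\in\Sigma_0$, both $f_v$ and $\widehat f_v$ are supported on elements $X$ with $F_v[X]\simeq F_v[Y]$;
\item $I_\oo(f;\Phi)$ is non-zero for the class of $Y$, and zero for every other class.
\end{itemize}
\end{proposition}

\begin{proof}
By uniqueness, $\Per_Y=\bigotimes_{v\in\Sigma_1}\ell_v\otimes\Per'$ for a functional $\Per'$ away from $\Sigma_1$. Choose a pure tensor $\Phi'$ with $\Per'(\Phi')=1$; this completes $\Phi$. The function $\phi(g)=\Per'(\omega(g)\Phi')$ is continuous and left invariant under the adelic points of $G_Y$ away from $\Sigma_1$. Hence $\mathrm{Re}\,\phi\geq\half$ on a neighbourhood $\prod_{v\notin\Sigma_1}\Omega_v$ of the identity. Let $\Sigma\supset\Sigma_0\cup\Sigma_1$ be a finite set of places, containing the real ones, outside which $\Omega_v=G(O_v)$ and (b) holds for $Y$.

For each $v\notin\Sigma_1$ the function $f_v$ will have the following property:
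\begin{itemize}
\item[$(*)$] on the set $\{Z:p_Z=p_Y\}$ it is non-negative, positive at $Y$, and supported in $Y\cdot\ad(\Omega_v)$.
\end{itemize}
For $v\notin\Sigma$ take the characteristic function of $\g(O_v)$. For $v\in\Sigma$ outside $\Sigma_0\cup\Sigma_1$, take a non-negative bump function at $Y$ with small support, and use (c). For $v\in\Sigma_0$, fix a lattice $\Lambda\subset\g(F_v)$ with dual lattice $\Lambda^\vee$ relative to $\psi_v$, and put
\[
f_v(Z)=\mathbf 1_{Y+\varpi^{2m}\Lambda}(Z)\,\psi_v\big(\varpi^{-3m}\langle Y,Z-Y\rangle\big)
\]
with $m$ large. Then $\widehat f_v$ is supported on $\varpi^{-3m}(Y+\varpi^m\Lambda^\vee)$, so the first assertion follows from (c). If $f_v(Z)\neq0$ and $p_Z=p_Y$, then $\langle Z,Z\rangle=\langle Y,Y\rangle$, and so
\[
2\langle Y,Z-Y\rangle=-\langle Z-Y,Z-Y\rangle\in\varpi^{4m}\langle\Lambda,\Lambda\rangle.
\]
Thus $f_v(Z)=1$ for large $m$, and $(*)$ holds.

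If a rational class meets the support of $f$ after adelic conjugation, the coefficients of its characteristic polynomial lie in a lattice of $(F\otimes\mathbb R)^n$ which depends only on the finite components of $f$. After shrinking the supports at the real places, this polynomial must be $p_Y$. By $(*)$ and (a), the class is that of $Y$. Its contribution is $\prod_{v\in\Sigma_1}I_v(Y;f_v,\Phi_v)$ times an orbital integral weighted by $\phi$, and the latter has positive real part by $(*)$.
\end{proof}

\section{Degeneration of local mirabolic integrals}\label{local section}

Throughout this section $v=w\bar w$ is split, and $y\in\mathfrak{gl}_n(F_v)$ is diagonal with distinct entries. Let $K_v=\mathrm{GL}_n(O_v)$, and let $\mathfrak b\supset\mathfrak n$ be the spaces of upper and strictly upper triangular matrices over $F_v$. For a row vector $x$ and a column vector $\xi$, put
\[
\Delta(X,x)=\det\big(x;\,xX;\,\dots;\,xX^{n-1}\big),\qquad
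\Delta^*(X,\xi)=\det\big(\xi,X\xi,\dots,X^{n-1}\xi\big).
\]
Given Schwartz functions $f$ and $\Phi$, a diagonal matrix $d$, and $\mu_s=\chi_w|\cdot|^{s-1}$, define
\begin{align*}
\Psi(X,x)&=\int_{K_v}f\big(X\cdot\ad(k)\big)\Phi(xk)\chi_w(\det k)\dd k,\\
J_d(s)&=\int_{\mathfrak n}\int_{F_v^n}\Psi(d+N,x)\,\mu_s\big(\Delta(d+N,x)\big)\dd x\dd N.
\end{align*}
For $\mathrm{Re}(s)>1$ the integrand is continuous and compactly supported, so $J_d(s)$ is continuous in $d$.

\begin{proposition}\label{local proposition}
Suppose that $\chi_w$ has infinite order, and let $\mathcal E$ be any \'etale $F_v$-algebra of degree $n$. Then there are $f$ and $\Phi$ such that $I_v(y;f,\Phi)\neq0$ and $\widehat f$ is supported on matrices $X$ with $F_v[X]\simeq\mathcal E$.
\end{proposition}

\begin{proof}
Let $d$ have distinct entries and put $\mathrm{V}(d)=\prod_{i<j}(d_j-d_i)$. For $u\in1+\mathfrak n$,
\[
\Delta\big(d\cdot\ad(u),xu\big)=\Delta(d,x)=\mathrm V(d)\,x_1\cdots x_n,
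\]
and $u\mapsto d\cdot\ad(u)$ is an isomorphism onto $d+\mathfrak n$ with Jacobian $|\mathrm V(d)|$. It follows that $J_d(s)$ converges absolutely for $\mathrm{Re}(s)>0$, locally uniformly in $s$ and $d$. Writing $g=uk$ in (\ref{local integral}) gives, for suitable Haar measures,
\begin{equation}\label{I and J}
J_d(\half)=\chi_w(\mathrm V(d))\,|\mathrm V(d)|^{1/2}\,I_v(d;f,\Phi).
\end{equation}
The condition on the support of $\widehat f$ is preserved when $f(X)$ is replaced by $f(tX)$. So it is enough to find $f,\Phi$ which satisfy this condition, and $t\in F_v^\times$, such that $J_{ty}(\half)\neq0$. Take $f$ and $\Phi$ from Lemma \ref{nilpotent lemma} below, so that the continuation of $J_0(s)$ is holomorphic and non-zero at $s=\half$.

With $z=q^{-s'}$, consider
\begin{equation}\label{generating series}
Z(s,z)=\int_{O_v}J_{ty}(s)|t|^{s'-1}\dd t=\sum_{m\geq0}Z_m(s)z^m,\qquad
Z_m(s)=q^m\int_{\varpi^mO_v^\times}J_{ty}(s)\dd t.
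\end{equation}
Each $Z_m$ is holomorphic for $\mathrm{Re}(s)>0$. The integral $Z$ has the form (\ref{igusa}) in the variables $(t,N,x)$, with $D_1=\Delta(ty+N,x)$, $D_2=t$ and $\lambda=\chi_w$. Hence $QZ=R$.

Since $\chi_w$ has infinite order, $\chi_w(\varpi)$ is not a root of unity, so none of its positive powers is a positive real number. Therefore a factor (\ref{factors}) vanishes at $(s,z)=(\half,1)$ only if $a=b=0$. After multiplying $Q$ and $R$ by $1-z$ if necessary,
\[
Q=(1-z)^rQ_1,\qquad r\geq1,\qquad Q_1(\half,1)\neq0.
\]

Let $\mathrm{Re}(s)>1$. Then $Z_m(s)\to\mathrm{vol}(O_v^\times)J_0(s)$ as $m\to\infty$. By Abel's theorem, $(1-z)Z(s,z)$ tends to the same limit as $z\to1^-$. Hence $R$ is divisible by $(1-z)^{r-1}$, and the quotient $R_1$, a polynomial in $z$, satisfies
\begin{align}
R_1(s,z)&=(1-z)\,Q_1(s,z)\sum_{m\geq0}Z_m(s)z^m,\label{first identity}\\
R_1(s,1)&=\mathrm{vol}(O_v^\times)\,Q_1(s,1)\,J_0(s).\label{second identity}
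\end{align}
Both identities continue to $s=\half$, the first one coefficient by coefficient in $z$. The second shows that $R_1(\half,1)\neq0$. The first then shows that $Z_m(\half)\neq0$ for some $m$, which provides the required $t$.
\end{proof}

The integral $J_0(s)$ is the local analogue of the Jordan block integral in \cite[Lemma 3.3]{Ch20}. Like that integral, it is a product of Tate integrals at $s,2s-1,\dots,ns-n+1$.

\begin{lemma}\label{nilpotent lemma}
Under the hypotheses of Proposition \ref{local proposition}, there are $f$ and $\Phi$ such that $\widehat f$ is supported on matrices $X$ with $F_v[X]\simeq\mathcal E$, and
\[
J_0(s)=c\prod_{j=1}^n\gamma(\mu_s^j)
\]
with a constant $c>0$. In particular $J_0$ is holomorphic and non-zero at $s=\half$.
\end{lemma}

\begin{proof}
For $N\in\mathfrak n$ put $a_0=x_1$ and $a_i=N_{i,i+1}$. The matrix with rows $xN^j$ is triangular, so $\Delta(N,x)=\prod_{i=0}^{n-1}a_i^{n-i}$. Let $\Xi\in\mathcal S(F_v^n)$ be the integral of $\Psi$ along the fibres of $(N,x)\mapsto a$. Then for $\mathrm{Re}(s)>1$,
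\[
J_0(s)=\int_{F_v^n}\Xi(a)\prod_{i=0}^{n-1}\mu_s(a_i)^{n-i}\dd a.
\]

Let $\widehat\Phi$ be the Fourier transform for the pairing $x\xi$, and let $e_1$ be the first standard column vector. Let $H(a)$ be the coset of $\mathfrak b$ consisting of the matrices with subdiagonal entries $a_1,\dots,a_{n-1}$ and zeros further below. Since $\mathfrak b$ is the orthogonal complement of $\mathfrak n$, Fourier inversion gives
\[
\widehat\Xi(a)=\int_{H(a)}\int_{K_v}\widehat f\big(X\cdot\ad(k)\big)\,\widehat\Phi(a_0k^{-1}e_1)\,\chi_w(\det k)\dd k\dd X.
\]
For $X\in H(a)$ the matrix with columns $X^je_1$ is triangular, and so
\[
\Delta^*\big(X\cdot\ad(k),a_0k^{-1}e_1\big)=\det(k)^{-1}\prod_{i=0}^{n-1}a_i^{n-i}.
\]
Put $\varphi_s=(\widehat f\otimes\widehat\Phi)\cdot\mu_s(\Delta^*)^{-1}$. Applying (\ref{tate}) in each variable $a_i$ yields
\begin{equation}\label{dual integral}
J_0(s)=\prod_{j=1}^n\gamma(\mu_s^j)\int_{(F_v^\times)^n}\int_{H(a)}\int_{K_v}\varphi_s\big(X\cdot\ad(k),a_0k^{-1}e_1\big)\dd k\dd X\prod_i\frac{\mathrm da_i}{|a_i|}.
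\end{equation}

Let $X_1$ be the companion matrix, with ones on the subdiagonal, of a generator of $\mathcal E$. Then $\Delta^*(X_1,e_1)=1$. Define $f$ and $\Phi$ by taking $\widehat f$ and $\widehat\Phi$ to be the characteristic functions of compact open neighbourhoods of $X_1$ and $e_1$. Choose these so small that, on their product, $F_v[X]\simeq\mathcal E$ and $\Delta^*$ is a unit in the kernel of $\chi_w$. Then $\varphi_s$ is a characteristic function independent of $s$.

On the support of the integrand in (\ref{dual integral}) the $a_i$ are bounded and $\prod_i|a_i|^{n-i}=1$, so this support is compact. It is open, and contains the point $a=(1,\dots,1)$, $X=X_1$, $k=1$. The integral is therefore a positive constant. Finally $\mu_{1/2}^j$ is neither $1$ nor $|\cdot|^{-1}$, because $\chi_w^j\neq1$.
\end{proof}

\section{Non-vanishing of central values}

\begin{lemma}\label{infinite order}
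If $w$ lies above a rational prime $p$ which splits completely in $F'$, then $\chi_w$ has infinite order.
\end{lemma}

\begin{proof}
The archimedean components of $\chi$ are $(z/|z|)^{m_\sigma}$ with $m_\sigma$ odd, where $\sigma$ ranges over a CM type. Let $\alpha$ generate a positive power of the prime ideal of $w$. After raising $\alpha$ to a power, all finite components of $\chi$ other than $\chi_w$ are trivial on $\alpha$. Then
\[
\chi_w(\alpha)^{-2}=\prod_\sigma\big(\sigma\alpha/\overline{\sigma\alpha}\big)^{m_\sigma}.
\]
Fix a $p$-adic valuation of $\overline\Q\subset\mathbb C$. Exactly one embedding of $F'$ induces $w$, so exactly one of the numbers $\sigma\alpha,\overline{\sigma\alpha}$ is a non-unit. Hence the product is not a root of unity.
\end{proof}

\begin{theorem}[Non-vanishing over $S_n$-extensions]\label{main theorem}
Let $\chi$ be a conjugate symplectic Hecke character for the CM extension $F'/F$. Let $E_0$ be an \'etale $F$-algebra of degree $n\geq2$ whose splitting field does not contain $F'$, and suppose that $L(\half,\chi_{E_0})\neq0$. Let $\Sigma_0,\Sigma_1$ be disjoint finite sets of finite places. Suppose that each $v\in\Sigma_1$ splits completely in $E_0$ and splits as $w\bar w$ in $F'$ with $\chi_w$ of infinite order, and let $\mathcal E_v$ be an arbitrary \'etale $F_v$-algebra of degree $n$. Then there are infinitely many extensions $E/F$ of degree $n$ with Galois group $S_n$ such that
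\begin{itemize}
\item $L(\half,\chi_E)\neq0$;
\item $E_v\simeq E_{0,v}$ if $v$ is real or $v\in\Sigma_0$, and $E_v\simeq\mathcal E_v$ if $v\in\Sigma_1$.
\end{itemize}
In particular this applies to $E_0=F^n$ whenever $L(\half,\chi)\neq0$.
\end{theorem}

\begin{proof}
By the Chebotarev density theorem there is a place $v_0$ inert in $F'$ and completely split in $E_0$. Add it to $\Sigma_0$. By the same theorem and Lemma \ref{infinite order}, infinitely many places satisfy the conditions imposed on $\Sigma_1$. Add three new ones, with $\mathcal E_v$ unramified of residue degrees $(n)$, $(n-1,1)$ and $(2,1,\dots,1)$. Any algebra with these completions is a field whose Galois group is transitive and contains an $(n-1)$-cycle and a transposition, and hence is $S_n$.

Write $E_0=\prod_iE_i$. Each $E_i'$ is a field and $L(\half,\chi_{E_i})\neq0$, so (d) provides hermitian lines $W_i$ with $\Per_{W_i}\neq0$. Let $V=\bigoplus_iW_i$ with the trace form, and let $Y\in\g(F)$ be multiplication by a generator of $E_0$. Then $Y$ is admissible, and $\Per_Y\neq0$ by Proposition \ref{period proposition}.

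For $v\in\Sigma_1$ choose $f_v,\Phi_v$ by Proposition \ref{local proposition} with $\mathcal E=\mathcal E_v$, and extend them by Proposition \ref{isolation}. Both $f$ and $\widehat f$ are admissible, so Proposition \ref{trace formula} gives
\[
\sum_\oo I_\oo(\widehat f;\Phi)=\sum_\oo I_\oo(f;\Phi)\neq0.
\]
Choose $X$ in a class with $I_\oo(\widehat f;\Phi)\neq0$, and put $E=F[X]$. The support of $\widehat f$ forces the required completions at $\Sigma_0\cup\Sigma_1$. Moreover $\Per_X\neq0$, so $L(\half,\chi_E)\neq0$ by Proposition \ref{period proposition}. The same proposition, applied to both $X$ and $Y$, gives $E_v\simeq E_{0,v}$ at the real places.

Finally, one may add to $\Sigma_1$ a further place of arbitrarily large norm with $\mathcal E_v$ ramified. Hence infinitely many fields $E$ occur.
\end{proof}

\begin{theorem}[CM elliptic curves over $S_n$-fields]\label{elliptic theorem}
Let $A/\Q$ be an elliptic curve with complex multiplication such that $L(A,1)\neq0$, and let $n\geq2$.
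\begin{itemize}
\item For every finite set $\Sigma_0$ of primes there are infinitely many totally real $S_n$-fields $E$, completely split at $\Sigma_0$, such that $L(A/E,1)\neq0$, $A(E)=A(\Q)$, and the Tate--Shafarevich group of $A/E$ is finite. As $x\to\infty$, the number of them with discriminant at most $x$ is $\gg x^{c_n}$, where $c_n>0$ depends only on $n$.
\item For every signature $(r_1,r_2)$ with $r_1+2r_2=n$ there are infinitely many $S_n$-fields $E$ of that signature with $L(A/E,1)\neq0$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $F=\Q$ and let $F'=\Q(\sqrt{-D})$ be the field of complex multiplication. By Deuring's theorem there is a conjugate symplectic $\chi$ with $L(A/E,s)=L(s-\half,\chi_E)$ for every $E$. For totally real $E$, the curve $A/E$ is modular by automorphic induction.

Since $\eta_\infty(-1)=-1$, there is a prime $\ell$, necessarily non-split, with $\chi_\ell(-1)=\eta_\ell(-1)=-1$. As $-1$ has norm $1$, the character $\chi_\ell$ does not factor through the norm. So the automorphic representation of $A$ is supercuspidal at $\ell$.

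Add $\ell$ to $\Sigma_0$ and apply Theorem \ref{main theorem} to $E_0=\Q^n$. The resulting fields are completely split at $\ell$, so by (f) both $A(E)$ and the Tate--Shafarevich group are finite. If $A(E)\neq A(\Q)$, then $E$ is generated by a torsion point, because it has no intermediate subfields. By Northcott's theorem there are only finitely many torsion points of degree $n$, so this excludes finitely many $E$. The lower bound for the number of fields is Proposition \ref{counting}.

For the second assertion, the case $n=2$ of the first gives a real quadratic field $\Q(\sqrt d)$ with non-zero $L$-value. The imaginary quadratic field $E_1=\Q(\sqrt{-Dd})$ differs from $F'$ and satisfies $E_1'=F'(\sqrt d)$, so it has the same $L$-value. Apply Theorem \ref{main theorem} to $E_0=\Q^{r_1}\times E_1^{r_2}$.
\end{proof}

\begin{remark}
The Fermat cubic satisfies the hypotheses of Theorem \ref{elliptic theorem}. Thus in every degree $n\geq2$ there are infinitely many totally real $S_n$-fields in which $x^3+y^3=z^3$ forces $xyz=0$. Theorem \ref{main theorem} applies equally to CM forms of higher even weight with trivial character.

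The method does not reach curves without complex multiplication or curves with $L(A,1)=0$. The exponent $c_n$ is small, and the positive proportion predicted in \cite{LT21} is not obtained.
\end{remark}

\appendix
\section{Appendix: Counting the fields}

\paragraph{Conventions}
Keep the setting of Theorem \ref{elliptic theorem} with $E_0=\Q^n$. The space $V$ is then definite, and one may take $Y=y=\mathrm{diag}(1,\dots,n)$. Fix the functions $f,\Phi$ from the proof of Theorem \ref{main theorem}. Let $p=w\bar w$ be a prime split in $F'$ which is large in terms of these data, so that everything is unramified at $p$. The letter $C$ denotes constants which depend only on $n$ and may change from one occurrence to the next.

\begin{lemma}\label{uniform lemma}
There are $f_p,\Phi_p$ such that $|I_p(y;f_p,\Phi_p)|\geq p^{-C}$ and $\widehat f_p$ is supported on matrices which generate a totally ramified extension of degree $n$. These functions and their Fourier transforms are bounded by $p^C$ and supported on points with coordinates in $p^{-C}\Z_p$.
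\end{lemma}

\begin{proof}
Follow Section \ref{local section} with $X_1$ the companion matrix of $t^n-p$, and with the neighbourhoods $X_1+p^2\mathfrak{gl}_n(\Z_p)$ and $e_1+p\Z_p^n$. All characteristic polynomials on the first neighbourhood are Eisenstein, and $\Delta^*$ is a unit on the product. So the formula of Lemma \ref{nilpotent lemma} holds. Its constant satisfies $c\geq p^{-C}$, since the support in (\ref{dual integral}) contains a congruence class modulo $p^2$.

The test function $\mathbf 1_{\Z_p}(t)\Psi(ty+N,x)$ in (\ref{generating series}) is invariant under integral translations, and is supported on points with coordinates in $p^{-2}\Z_p$. Both $D_1$ and $D_2$ are homogeneous. After rescaling all variables by $p^2$, the test function therefore becomes a function on integral points modulo $p^2$.

Fix an embedded resolution over $\Q$ of $D_1D_2=0$. It depends only on $n$ and has good reduction at large $p$. As in Denef \cite{D87}, every residue disc of the resolution has coordinates in $p\Z_p$ in which $D_1$, $D_2$ and the Jacobian are units times monomials with exponents at most $C$. The test function is constant on cosets modulo $p^2$ in these coordinates. The integral over each coset is a product of monomials of degree at most $C$ and geometric series. It follows that $Q$ can be chosen with at most $C$ factors (\ref{factors}), all having exponents at most $C$ in absolute value, and that $R_1$ has degree at most $C$ in $z$.

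The number $\sqrt p\,\chi_w(p)$ is an integer of $F'$ of norm $p$. Hence a non-zero number $1-p^{a/2}\chi_w(p)^b$ with $|a|,|b|\leq C$ has degree at most $4$ and height at most $p^C$, so its absolute value lies between $p^{-C}$ and $p^C$. Applying this to the factors of $Q_1(\half,1)$ and $J_0(\half)$ in (\ref{second identity}) gives $|R_1(\half,1)|\geq p^{-C}$. By (\ref{first identity}), $|Z_m(\half)|\geq p^{-C}$ for some $m\leq C$. Thus $|J_{ty}(\half)|\geq p^{-C}$ for some $t\in p^m\Z_p^\times$. Rescale the function on $\mathfrak{gl}_n(\Q_p)$ by $t$ and use (\ref{I and J}).
\end{proof}

\begin{proposition}\label{counting}
For every such $p$, one of the fields $E$ in Theorem \ref{main theorem} is ramified at $p$ and has discriminant at most $p^C$. Hence the number of these fields with discriminant at most $x$ is $\gg x^{c_n}$ for some $c_n>0$.
\end{proposition}

\begin{proof}
Replace the components of $f$ and $\Phi$ at $p$ by those of Lemma \ref{uniform lemma}. The characteristic polynomials allowed by the finite components of $f$ now lie in $p^{-C}$ times a fixed lattice. Contracting the bump function $f_\infty$ towards $Y$ by a factor $p^{-C}$ therefore isolates the class of $Y$ again. The unramified local integral at $p$ tends to $1$ as $p\to\infty$, so the proof of Proposition \ref{isolation} gives
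\begin{equation}\label{lower bound}
\Big|\sum_\oo I_\oo(\widehat f;\Phi)\Big|=\Big|\sum_\oo I_\oo(f;\Phi)\Big|\geq p^{-C}.
\end{equation}

The function $\Phi_p$ is a combination of at most $p^C$ Heisenberg translates of $\mathbf 1_{\Z_p^n}$, with coefficients at most $p^C$. The original theta function extends continuously to the adelic quotient of the semidirect product of $G$ with the Heisenberg group, which is compact. Hence $|\theta(g;\Phi)|\leq p^C$.

The norm $\|X\|=\langle X,X\rangle^{1/2}$ is invariant under $G(\mathbb R)$. For $g$ in a fixed compact set covering $G(\Q)\backslash G(\A)$, the elements contributing to $K(g;\widehat f)$ lie in $p^{-C}$ times a fixed lattice, and
\[
\big|\widehat f\big(X\cdot\ad(g)\big)\big|\leq p^C(1+\|X\|)^{-n^2-1}.
\]
The classes with $\|X\|>T$ thus contribute at most $p^C/T$ to (\ref{lower bound}). Taking $T$ to be a suitable power of $p$, some class with $\|X\|\leq p^C$ has $I_\oo(\widehat f;\Phi)\neq0$.

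As before, $E=\Q[X]$ satisfies the conclusions of Theorem \ref{main theorem}, and it is ramified at $p$. A multiple of $X$ by a positive integer at most $p^C$ is an algebraic integer whose conjugates are at most $p^C$ in absolute value. Hence $\mathrm{disc}(E)\leq p^C$.

There are $\gg x^{1/C}/\log x$ split primes up to $x^{1/C}$, and a field of discriminant at most $x$ is ramified at $O(\log x)$ primes. The last assertion follows.
\end{proof}

\end{document}
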